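# Trace polynomials for virtually special groups: separating conjugacy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every group acting geometrically and virtually specially on a CAT(0) cube complex, we construct a representation into some $\mathrm{SL}_n(\mathbb C)$ whose character takes different values on different conjugacy classes. The method covers right-angled Artin and Coxeter groups, cubulated hyperbolic groups, and fundamental groups of orientable finite-volume hyperbolic 3-manifolds. The character is assembled from state sums of local matrices. It follows that all these groups, and their finite-index subgroups, have polynomially bounded conjugacy separability growth.

## 1. Introduction

An element $g$ of a finitely generated group $\Gamma$ defines a function $\rho\mapsto\mathrm{Tr}\,\rho(g)$ on the character variety
$$\mathrm{Hom}(\Gamma,\mathrm{SL}_n(\mathbb C))/\!\!/\mathrm{SL}_n(\mathbb C).$$
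This function depends only on the conjugacy class of $g$, and one would like to recover the class from it. For $n=2$ this is impossible already in free groups [Hor72]. Lawton–Louder–McReynolds [LLM17] say that $\Gamma$ has *property (A)* if the character of a single representation, of some dimension $n$, separates all conjugacy classes.

There is a parallel problem for finite quotients. Let $\mathrm{Conj}_\Gamma(\ell)$ be the least number such that any two non-conjugate elements of word length at most $\ell$ remain non-conjugate in a quotient of at most that order. This function, the *conjugacy separability growth*, is finite exactly when $\Gamma$ is conjugacy separable. Property (A) forces it to be polynomially bounded [LLM17].

Finiteness is known for right-angled Artin groups and their finite-index subgroups [Min12], for fundamental groups of compact orientable 3-manifolds [HWZ13], and for virtually compact special hyperbolic groups [MZ16]. Much less is known about growth. For free and surface groups, [LLM17] gives a bound of the form $\ell^{\ell^2}$, and conjectures that free groups have neither property (A) nor a polynomial bound; see also [Kap26, Problem 10.9]. The survey [DFP22, §4] records that no estimate was available for right-angled Artin groups other than free and free abelian ones. It raises the problem for these groups, for their finite-index subgroups, and for 3-manifold groups.

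**Question 1.** Do right-angled Artin groups, their finite-index subgroups, and hyperbolic 3-manifold groups have property (A)? Is their conjugacy separability growth polynomially bounded?

We answer both parts affirmatively, in a setting that allows torsion and flats.

**Theorem 2** (Theorem 12 and Complement 13). *Let $\Gamma$ act properly and cocompactly on a CAT(0) cube complex, and suppose that a finite-index subgroup acts freely with special quotient. Alternatively, let $\Gamma$ be the fundamental group of an orientable finite-volume hyperbolic 3-manifold. Then there is a representation $\rho:\Gamma\to\mathrm{SL}_n(\mathbb C)$ such that*
$$\mathrm{Tr}\,\rho(g)=\mathrm{Tr}\,\rho(h)\quad\Longleftrightarrow\quad g\text{ and }h\text{ are conjugate in }\Gamma.$$
*Moreover, $\mathrm{Conj}_\Gamma(\ell)\leqslant C\ell^D$ for some constants $C,D$.*

By Agol's theorem [Ago13], the first hypothesis holds for every hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. It also holds for free groups, contrary to the conjectures above. Our concern is the general case, which cannot be reduced to the free one by homomorphisms: the group of a rational homology sphere, for instance, has no non-trivial free quotient.

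The construction resembles the local-to-global method that Douglas [Dou21], building on Fock–Goncharov [FG06], uses for $\mathrm{SL}_n$-trace polynomials. There, a curve is cut along the edges of a triangulation. Each piece receives a matrix made of a triangular part, which lets the state move in one direction only, and diagonal parts, which record the edges crossed. The trace is a sum over compatible states, and invariance is checked on local moves. Our traces are also state sums, in commuting variables, with hyperplanes in place of edges. The local move is now the passage across a square. The states are chosen so that one coefficient of the sum is the six-point correlation function of a finite set that encodes the loop. A theorem of Grünbaum–Moore [GM95] then recovers the set.

This treats right-angled Artin groups (§§2–3). The passage to virtually special groups (§§5–6) requires uniform control of roots. For this we use Minasyan's commuting retractions [Min12], and a cohomological argument modelled on [MZ16, BZ24].

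We do not determine the least $n$ or $D$. In particular, we say nothing about trace equivalence in $\mathrm{SL}_3$.

## 2. Trace polynomials for positive words

In this section we separate words without inverse letters, up to commutation and rotation.

### 2.1. Combinatorial setup

Let $\Delta$ be a finite simplicial graph with vertex set $V$, whose elements we call *letters*. The set of neighbours of $s$ is $\mathrm{lk}(s)$. Two letters are *dependent* if they are distinct and not adjacent. A non-empty set of letters is *connected* if the dependence relation makes it a connected graph.

Two words are *cyclically equivalent* if they are related by a sequence of the following moves and their inverses:

* **Move (I):** exchange two consecutive letters that are adjacent in $\Delta$.
* **Move (II):** carry the first letter to the end.

The *content* $\nu(w)\in\mathbb Z^V$ counts the occurrences of each letter in $w$. The *support* of $w$ is the set of letters that occur.

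### 2.2. Cuts

In §§2.2–2.4, assume that $V$ is connected and that $w$ has support $V$ and content $\nu$. In the bi-infinite word $\cdots www\cdots$, number the occurrences of $s$ in order as $(s,i)$, $i\in\mathbb Z$, so that one chosen copy of $w$ contains $(s,1),\dots,(s,\nu_s)$ for every $s$.

**Definition 3.** A *cut* of $w$ is a vector $c\in\mathbb Z^V$ such that $(s,c_s)$ precedes $(s',c_{s'}+1)$ whenever $s,s'$ are dependent. The set of cuts is $C(w)$.

Cuts describe order ideals in a periodic heap of pieces [Vie86]. The set $C(w)$ contains $0$ and is invariant under translation by $\nu$. One coordinate of a cut bounds the coordinates dependent on it, and hence all coordinates. So the image
$$\overline C(w)\subset\mathbb Z^V/\mathbb Z\nu$$
is finite.

**Lemma 4.** *If $w,w'$ have the same content and $C(w')=C(w)-c$ for some $c\in\mathbb Z^V$, then they are cyclically equivalent.*

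*Proof.* Move (I) does not change the set of cuts. Move (II), applied to the letter $s$, translates it by $-e_s$.

Since $0\in C(w')$, the vector $c$ is a cut of $w$. After adding a multiple of $\nu$, assume $c\geqslant0$. If $c\neq0$, let $s$ be the earliest letter in $w$ with $c_s>0$. Any earlier letter $s'$ has $c_{s'}=0$, so it is adjacent to $s$ by the cut condition. We can therefore move $s$ to the front, and then to the end. This replaces $c$ by $c-e_s$. By induction we may assume $C(w)=C(w')$.

For dependent $s,s'$, the occurrence $(s,i)$ precedes $(s',j)$ if and only if some cut has $c_s\geqslant i$ and $c_{s'}<j$. One direction is the definition. For the other, cut the bi-infinite word just after $(s,i)$. Thus dependent occurrences appear in the same order in $w$ and $w'$. The first letter of $w$ can then be brought to the front of $w'$ by Moves (I), and we continue with the remaining letters. ∎

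### 2.3. Local matrices

Fix a letter $b\in V$.

**Definition 5.** A *height vector* is an $\eta\in\mathbb Z^V$ with $|\eta_s-\eta_{s'}|\leqslant1$ for all dependent $s,s'$. An *$s$-step* $\eta\to\tilde\eta$ changes at most the $s$-coordinate, subject to
$$\tilde\eta_s-\eta_s\in\{0,1\},\qquad \tilde\eta_s-\eta_{s'}\in\{0,1\}\quad\text{for all }s'\text{ dependent on }s.$$
A *state* is a tuple $(\eta^0,\dots,\eta^5)$ of height vectors with $\eta^0_b-\eta^j_b\in\{0,1\}$ for all $j$. An *$s$-transition* between two states consists of an $s$-step in each of the six entries. Its *weight* is the monomial
$$y^{\tilde\eta^0_s-\eta^0_s}\prod_{j=1}^5 z_{j,s}^{\,\tilde\eta^0_s-\tilde\eta^j_s}$$
in commuting variables $y$ and $z_{j,s}$.

The result of an $s$-step is again a height vector. Adding $\mathbf 1=(1,\dots,1)$ to all six entries preserves states, transitions and weights. Since $V$ is connected, there are finitely many classes of states under this translation.

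The *local matrix* $\mathbf M_s$ has rows and columns indexed by these classes. An entry is the total weight of the $s$-transitions from one representative of the row class to all representatives of the column class. For $w=s_1\cdots s_\ell$, put $\mathbf M_w=\mathbf M_{s_1}\cdots\mathbf M_{s_\ell}$. We use the same notation for other families of matrices.

**Lemma 6** (Move (I)). *If $s,s'$ are adjacent, then $\mathbf M_s\mathbf M_{s'}=\mathbf M_{s'}\mathbf M_s$.*

*Proof.* The conditions on an $s$-step, and its contribution to the weight, do not involve the $s'$-coordinates. The same holds with the letters exchanged. So the two steps may be performed in either order, with the same result and weight. In either order, the intermediate tuple has the $b$-coordinates of the initial state or of the final state, so it is a state. ∎

### 2.4. The state sum

Write $z_j^d=\prod_s z_{j,s}^{d_s}$ for $d\in\mathbb Z^V$.

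**Lemma 7** (State Sum Formula). *The coefficient of $y^{|V|}$ in $\mathrm{Tr}\,\mathbf M_w$ is*
$$\sum_{c^0\in C(w)/\mathbb Z\nu}\ \ \sum_{\substack{c^1,\dots,c^5\in C(w)\\ 0\leqslant c^j_b-c^0_b\leqslant\nu_b}}\ \prod_{j=1}^5 z_j^{\,c^j-c^0}.$$

*Proof.* The trace sums the weights of sequences of transitions along $w$, up to translation, whose final state is the initial state plus $m\mathbf 1$ for some $m$. Such a sequence has $y$-degree $m|V|$. So we need $m=1$.

Consider one entry, that is, a sequence of steps along $w$ from $\eta$ to $\eta+\mathbf 1$. Extend it periodically. Give each occurrence $(s,i)$ the height $\eta(s,i)$ of the $s$-coordinate just after it. This height is non-decreasing in $i$, and increases by $1$ when $i$ increases by $\nu_s$. Hence
$$\eta(s,i)=\left\lceil\frac{i-c_s}{\nu_s}\right\rceil \tag{1}$$
for a unique $c\in\mathbb Z^V$. Of two dependent occurrences, the later has at least the height of the earlier. Since $(s,c_s)$ has height $0$ and $(s',c_{s'}+1)$ has height $1$, the vector $c$ is a cut.

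Conversely, let $c$ be a cut and define heights by (1). Every $c+m\nu$ is a cut, so heights are non-decreasing along dependent occurrences. If $(s',j)$ is the last occurrence of a dependent letter $s'$ before $(s,i)$, then $(s',j+\nu_{s'})$ comes after $(s,i)$. Thus
$$\eta(s',j)\leqslant\eta(s,i)\leqslant\eta(s',j)+1.$$
The heights of the most recent occurrences therefore form a sequence of steps. This gives a bijection between such sequences and cuts, under which adding $\mathbf 1$ corresponds to subtracting $\nu$.

Now take six cuts. By (1), the condition on $b$-coordinates holds at all times exactly when $0\leqslant c^j_b-c^0_b\leqslant\nu_b$. Finally,
$$\sum_{i=1}^{\nu_s}\left\lceil\frac{i-c_s}{\nu_s}\right\rceil=\nu_s-c_s,$$
so the total exponent of $z_{j,s}$ is $c^j_s-c^0_s$. ∎

### 2.5. Recovering a word: first result

The *six-point correlation* of a finite subset $C$ of an abelian group is the function
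$$(d_1,\dots,d_5)\longmapsto\#\{c\in C:\ c+d_j\in C\text{ for all }j\}.$$

**Proposition 8.** *In a finitely generated abelian group with cyclic torsion subgroup, two non-empty finite sets with the same six-point correlation are translates of one another.*

For finite cyclic groups this is due to Grünbaum–Moore [GM95]; see also [Peb04]. Appendix A contains a proof.

We now drop the assumptions on $V$ and $w$.

**Theorem 9.** *There are complex matrices $\mathbf T_s$, $s\in V$, of determinant $1$ and commuting for adjacent letters, with the following properties. Every non-empty word $w$ has $\mathrm{Tr}\,\mathbf T_w\neq0$. If $w,w'$ are non-empty and $\mathrm{Tr}\,\mathbf T_w=\kappa\,\mathrm{Tr}\,\mathbf T_{w'}$ with $\kappa\in\mathbb Q$, then $w$ and $w'$ are cyclically equivalent.*

*Proof.* For each connected $S\subseteq V$, let $\mathbf M^S_s$ be the local matrices for the alphabet $S$, and put $\mathbf M^S_s=\mathbf{Id}$ for $s\notin S$. With new variables $\lambda,u_S,\xi_s$, define
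$$\mathbf B_s=\lambda\,\mathbf{Id}+\bigoplus_S u_S\mathbf M_s^S,\qquad \mathbf T_s=\begin{pmatrix}\xi_s&0\\0&\xi_s^{-1}\end{pmatrix}\oplus\delta_s^{-1}\mathbf B_s.$$
Give all variables algebraically independent complex values. Then $\det\mathbf B_s\neq0$, and we choose $\delta_s$ so that $\det\mathbf T_s=1$. Commutation follows from Lemma 6.

A non-empty word $w$ of content $\nu$ has
$$\mathrm{Tr}\,\mathbf T_w=\xi^{\nu}+\xi^{-\nu}+\delta^{-\nu}\,\mathrm{Tr}\,\mathbf B_w.$$
The last term is algebraic over the variables other than the $\xi_s$. So the trace is non-zero, and the assumed relation forces $\kappa=1$, $\nu(w')=\nu$ and $\mathrm{Tr}\,\mathbf B_w=\mathrm{Tr}\,\mathbf B_{w'}$. This last equality is a Laurent polynomial identity. Setting $\lambda=0$ and comparing powers of $u_S$ gives $\mathrm{Tr}\,\mathbf M^S_w=\mathrm{Tr}\,\mathbf M^S_{w'}$ for every $S$.

Let $S$ be a connected component of the common support. Let $w_S,w'_S$ be the subwords formed by the letters of $S$, and let $\nu_S$ be their content. Every element of $\mathbb Z^S/\mathbb Z\nu_S$ has a unique lift with $b$-coordinate in $[0,\nu_b)$. So Lemma 7 shows that $\overline C(w_S)$ and $\overline C(w'_S)$ have the same six-point correlation. The torsion of $\mathbb Z^S/\mathbb Z\nu_S$ is cyclic. By Proposition 8 and Lemma 4, the words $w_S$ and $w'_S$ are cyclically equivalent.

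Letters in different components are adjacent in $\Delta$. The moves can therefore be carried out on one component at a time, which transforms $w$ into $w'$. ∎

### 2.6. Example

Let $V=\{a,b,c\}$, with $a,c$ adjacent and no other edges, and let $w=abc$. Modulo $\nu=(1,1,1)$, the cuts are
$$(0,0,0),\quad(1,0,0),\quad(0,0,-1),\quad(1,0,-1).$$
They correspond to the words $abc$, $bca$, $cab$ and $cba$. The last is not a rotation of $w$; it is reached through $bca\to bac\to cba$. This is why a state carries a separate height for each letter.

## 3. Trace polynomials for right-angled Artin groups

### 3.1. Reduced words

The right-angled Artin group $A=A_\Delta$ is generated by $V$, with adjacent letters commuting. Let $\Delta^\pm$ be the graph on the symbols $s^{\pm1}$, $s\in V$, in which two symbols are adjacent when their underlying letters are.

A word in these symbols is *reduced* if it has no factor $xux^{-1}$ with all symbols of $u$ in $\mathrm{lk}(x)$. It is *cyclically reduced* if all its rotations are reduced. A shortest word in a conjugacy class is cyclically reduced. Powers of a cyclically reduced word $w$ are reduced, because a forbidden factor contains $x$ only once and so is no longer than $w$.

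Call a representation of a group into $\mathrm{SL}_n(\mathbb C)$ *separating* if non-conjugate elements have different traces and elements of infinite order have transcendental traces.

### 3.2. Local matrices for inverse letters

We use the standard automaton for reduced words; compare [LMW02]. Its states are the cliques $\sigma$ of $\Delta^\pm$, including the empty one. Define matrices acting on row vectors by
$$e_\sigma\mathbf E_x=\begin{cases}0,&x^{-1}\in\sigma,\\ e_{(\sigma\cap\mathrm{lk}(x))\cup\{x\}},&\text{otherwise.}\end{cases}$$
Then $\mathbf E_x^2=\mathbf E_x$ and $\mathbf E_x\mathbf E_{x^{-1}}=0$.

For adjacent $x,x'$, the two products of $\mathbf E_x$ and $\mathbf E_{x'}$ agree. Both kill $e_\sigma$ if $\sigma$ contains $x^{-1}$ or $x'^{-1}$. Otherwise both replace $\sigma$ by $(\sigma\cap\mathrm{lk}(x)\cap\mathrm{lk}(x'))\cup\{x,x'\}$.

Reading a reduced word from the empty clique never gives $0$. It ends at the set of symbols $x$ whose last occurrence is followed only by symbols of $\mathrm{lk}(x)$. If $w$ is cyclically reduced, this set is the same for $w$ and $w^2$, so the corresponding basis vector is fixed by $\mathbf E_w$. All entries of $\mathbf E_w$ are $0$ or $1$. Hence
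$$\mathrm{Tr}\,\mathbf E_w\in\mathbb Z_{>0}\qquad\text{for cyclically reduced }w. \tag{2}$$

**Theorem 10.** *The group $A_\Delta$ has a separating representation $\rho$. Two cyclically reduced words have the same trace under $\rho$ only if they are cyclically equivalent over $\Delta^\pm$.*

*Proof.* Take the matrices $\mathbf T_x$ of Theorem 9 for $\Delta^\pm$. Choose $t$ transcendental over the field generated by their entries, and put
$$\rho(x)=t\,\mathbf E_x\otimes\mathbf T_x+t^{-1}\,\mathbf E_{x^{-1}}\otimes(\mathbf T_{x^{-1}})^{-1}+(\mathbf{Id}-\mathbf E_x-\mathbf E_{x^{-1}})\otimes\mathbf{Id}.$$
The three idempotents are orthogonal, so $\rho(x)\rho(x^{-1})=\mathbf{Id}$. Adjacent symbols give commuting matrices. By symmetry, $\mathbf E_x$ and $\mathbf E_{x^{-1}}$ have equal rank, so $\det\rho(x)=1$.

For a word of length $\ell$,
$$\mathrm{Tr}\,\rho(w)=t^\ell\,(\mathrm{Tr}\,\mathbf E_w)(\mathrm{Tr}\,\mathbf T_w)+\text{lower powers of }t.$$
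If $w$ is cyclically reduced, the leading coefficient is non-zero by (2) and Theorem 9. So the trace determines $\ell$, and it is transcendental when $\ell>0$. If two non-empty cyclically reduced words have equal traces, we compare leading coefficients and apply Theorem 9. Cyclically equivalent words are conjugate, so $\rho$ is separating. ∎

In particular, we recover the known fact that conjugate cyclically reduced words are cyclically equivalent.

## 4. Main theorem: trace polynomials for virtually special groups

### 4.1. Virtually special groups

Following Haglund–Wise [HW08], a non-positively curved cube complex is *special* if its hyperplanes are two-sided, none intersects or directly osculates itself, and no two both intersect and osculate. Covers of special complexes are special.

**Definition 11.** In this paper, a group is *virtually special* if it acts properly and cocompactly on a CAT(0) cube complex in such a way that some finite-index subgroup acts freely with special quotient. A group has *unique roots* if $g^k=h^k$ with $k\geqslant1$ implies $g=h$.

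### 4.2. Main result

**Theorem 12.** *A group $\Gamma$ has a separating representation in each of the following cases.*

* **(a)** *$\Gamma$ is virtually special.*
* **(b)** *$\Gamma$ is a retract of a finite-index subgroup of $A_\Delta\rtimes Q$, where $Q$ is a finite group acting on $\Delta$.*
* **(c)** *$\Gamma$ has unique roots and contains a finite-index subgroup of type (a) or (b).*

**Complement 13.** *Every such group, and each of its finite-index subgroups, has the following properties.*

* *(Polynomial Growth Property) There are constants $C,D$ with $\mathrm{Conj}_\Gamma(\ell)\leqslant C\ell^D$ for all $\ell\geqslant1$. In particular, the group is conjugacy separable.*
* *(Logspace Property) The conjugacy problem is decidable in deterministic logarithmic space.*

The proofs are given in §6.

Right-angled Artin and Coxeter groups are of type (a) [HW08]. So are cubulated hyperbolic groups [Ago13], including closed hyperbolic 3-manifold groups [BW12]. The group of an orientable cusped finite-volume hyperbolic 3-manifold has a finite-index subgroup of type (a) [Wis21]. It also has unique roots, because it is torsion-free and its non-trivial elements have abelian centralizers. It is therefore of type (c).

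**Remark 14.** If $\Gamma$ contains a non-abelian free group, then $\mathrm{Conj}_\Gamma$ is bounded below by a positive power of $\ell$, as one sees already by separating elements from the identity [KM11]. The upper bound is thus of the correct type. The theorem does not extend to all finitely generated subgroups of right-angled Artin groups, since some subgroups of $F_2\times F_2$ have unsolvable conjugacy problem [Mil71].

## 5. Covers, extensions and retractions

### 5.1. Notation

For $S\subseteq V$, let $A_S$ be the subgroup generated by $S$, and let $r_S:A\to A_S$ kill the other letters. Put $\mathrm{lk}(S)=\bigcap_{s\in S}\mathrm{lk}(s)$, with $\mathrm{lk}(\varnothing)=V$.

Let $\mathcal N$ be the family of finite-index subgroups of $A$ that are mapped into themselves by every endomorphism. Every finite-index subgroup contains a member of $\mathcal N$. For a given $N\in\mathcal N$, a bar denotes the image in $\bar A=A/N$. The retractions descend to $\bar A$, and $r_Sr_{S'}=r_{S\cap S'}$. As in [Min12], it follows that
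$$\bar A_S\cap\bar A_{S'}=\bar A_{S\cap S'}. \tag{3}$$

### 5.2. Finite covers

**Proposition 15.** *For every $N\in\mathcal N$, there is a homomorphism from $N$ to a right-angled Artin group that is injective on conjugacy classes. Hence $N$ has a separating representation.*

*Proof.* Let $\Delta'$ have vertices $(s,\alpha\bar A_{\mathrm{lk}(s)})$, for $s\in V$ and $\alpha\in\bar A$. Two vertices are adjacent when their first entries are. In the Cayley graph of $\bar A$, label the $s$-edge starting at $\alpha$ by $(s,\alpha\bar A_{\mathrm{lk}(s)})$. Opposite sides of a commutation square have the same label. Reading a word $w$ from $\alpha$ gives a word $w^{(\alpha)}$ over $\Delta'$, and $w\mapsto w^{(1)}$ defines a homomorphism $N\to A_{\Delta'}$.

Suppose $g,h\in N$ have conjugate images. Write $g=awa^{-1}$ and $h=a'w'a'^{-1}$, with $a,a'\in A$ and $w,w'$ cyclically reduced. Then $w^{(\bar a)}$ and $w'^{(\bar a')}$ are cyclically reduced and conjugate, so they are cyclically equivalent.

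Each move on $w^{(\bar a)}$ comes from a move on $w$. For Move (II), we replace $(a,xu)$ by $(ax,ux)$, which leaves $g$ unchanged. We may therefore assume $w=w'$ and $w^{(\bar a)}=w^{(\bar a')}$.

Put $\gamma=\bar a^{-1}\bar a'$. Let $s_i^{\pm1}$ be the $i$-th symbol of $w$, and let $p_i$ be the prefix before it. Equality of the $i$-th labels says that
$$\bar p_i^{\,-1}\gamma\,\bar p_i\in\bar A_{\mathrm{lk}(s_i)}.$$
This holds for either sign, since $s_i$ centralizes $A_{\mathrm{lk}(s_i)}$. By induction on $i$, the element $\gamma$ commutes with $\bar p_i$ and lies in $\bar A_{\mathrm{lk}(s_i)}$.

By (3), $\gamma$ lifts to an element $c\in A_{\mathrm{lk}(S)}$, where $S=\{s_i\}$. This element commutes with $w$. Hence $a'c^{-1}a^{-1}$ lies in $N$ and conjugates $g$ to $h$. The last assertion follows from Theorem 10. ∎

### 5.3. Finite extensions

**Proposition 16.** *Let $H$ be a finitely generated torsion-free normal subgroup of index $k$ in $\Gamma$, with a separating representation. Suppose that, for all $g,h\in\Gamma$,*
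$$gH=hH\ \text{ and }\ g^k=h^k\quad\Longrightarrow\quad g\text{ and }h\text{ are conjugate.} \tag{$*$}$$
*Then $\Gamma$ has a separating representation.*

*Proof.* Let $\rho$ be the given representation and $\tau$ its character. For $q\in\Gamma/H$ and $1\leqslant j\leqslant2k$, put
$$f_{q,j}(g)=\sum_{\substack{x\in\Gamma/H\\ x^{-1}gx\in q}}\tau(x^{-1}g^kx)^j.$$

*Step 1: these functions are combinations of characters.* Let $\Gamma_q$ be the preimage of $\langle q\rangle$, let $m$ be the order of $q$, and let $\pi=\mathrm{Ind}_H^{\Gamma_q}\rho^{\otimes j}$. For $g\in q$, powers of $g$ represent the cosets of $H$ in $\Gamma_q$, so
$$\mathrm{Tr}\,\pi(g^k)=m\,\tau(g^k)^j.$$
By Newton's identities, $g\mapsto\mathrm{Tr}\,\pi(g^k)$ is an integer polynomial in the characters of the exterior powers of $\pi$. The indicator function of $q$ is a $\overline{\mathbb Q}$-linear combination of characters of $\Gamma_q/H$.

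Multiplying these two functions and inducing to $\Gamma$ gives $f_{q,j}$. So all the $f_{q,j}$ lie in the $\overline{\mathbb Q}$-span of finitely many characters $\chi_i$ of $\Gamma$. By construction, the corresponding representations have determinant $1$ on $H$.

*Step 2: elements of infinite order.* Let $g$ have infinite order, let $h$ be non-conjugate to $g$, and take $q=gH$. The transcendental number $a_1=\tau(g^k)$ occurs among the values of $\tau$ in the sum for $g$. It does not occur in the sum for $h$. Otherwise, since $\tau$ separates the classes of $H$, some conjugate of $h$ would lie in $gH$ and have $k$-th power $g^k$, contradicting $(*)$. Therefore
$$f_{q,j}(g)-f_{q,j}(h)=\sum_i\mu_ia_i^j,$$
with at most $2k$ distinct numbers $a_i$ and integers $\mu_i$, independent of $j$, and with $\mu_1\neq0$.

Choose a derivation $\partial$ of $\mathbb C$ with $\partial a_1\neq0$. If all these differences were algebraic, then $\sum_i\mu_ia_i^{j-1}\partial a_i=0$ for $1\leqslant j\leqslant2k$. Vandermonde's determinant would give $\mu_1\partial a_1=0$, a contradiction. So some difference $\chi_i(g)-\chi_i(h)$ is transcendental.

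All the representations are defined over one finitely generated field. Choose embeddings $\sigma_i$ of that field into $\mathbb C$ which send a transcendence basis to jointly algebraically independent tuples. Then $\chi=\sum_i\sigma_i\circ\chi_i$ is a character, and $\chi(g)-\chi(h)$ is transcendental for every pair $g,h$ as above. Taking $h=1$ shows that $\chi(g)$ is transcendental.

*Step 3: elements of finite order.* These satisfy $g^k=1$. By $(*)$, their conjugacy classes inject into those of $\Gamma/H$, so there are finitely many. Choose a character of $\Gamma/H$ with distinct values on distinct classes. Adding a large multiple of it to $\chi$ separates the classes of finite order and preserves the conclusion of Step 2.

The sum of $k$ copies of the resulting representation has determinant $1$ and is separating. ∎

### 5.4. Retractions

The following is the canonical completion and retraction of [HW08], carried out equivariantly.

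**Proposition 17.** *Every group of type (a) is of type (b).*

*Proof.* Let $\Gamma$ act on $X$, and choose a finite-index normal subgroup $H$ acting freely with special quotient. Let $Y$ be the cubical subdivision of $X/H$, and put $Q=\Gamma/H$. Orient each edge of $Y$ from the centre of the smaller cube to the centre of the larger. This orientation is $Q$-invariant and agrees on opposite sides of a square. We need two properties.

1. Distinct edges at a vertex are dual to distinct hyperplanes.
2. Two edges at a vertex span a square if their hyperplanes cross.

To check them, note that each hyperplane of $X/H$ gives two disjoint hyperplanes of $Y$, by two-sidedness. At the centre of a cube, incoming edges correspond to its facets, and outgoing edges to the cubes of one dimension higher containing it. A failure of (1) would give a self-intersection or a direct self-osculation in $X/H$. In (2), the only case to consider is that of two outgoing edges, which follows from the absence of inter-osculation and the flag condition.

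Let $\Delta$ be the crossing graph of the hyperplanes of $Y$. For a vertex $v$ and a symbol $s^{\pm1}$, follow the edge at $v$ dual to $s$ if there is one, and otherwise stay at $v$. This is well defined by (1).

For adjacent $s,s'$, property (2) shows that the two ends of an $s$-edge either both carry an $s'$-edge, forming a square, or both carry none. So reading $ss'$ and $s's$ gives homotopic paths. We obtain a right action of $A_\Delta$ on the vertices, and a homotopy class of paths $e(v,a)$ from $v$ to $v\cdot a$. Both are $Q$-equivariant.

Fix a base vertex $v$ and a lift of it to $X$. Path lifting identifies $\Gamma$ with the set of pairs $(p,q)$, where $q\in Q$ and $p$ is a homotopy class of paths from $v$ to $qv$. The product is
$$(p,q)(p',q')=(p\cdot q(p'),\,qq').$$
The subgroup
$$L=\{aq\in A_\Delta\rtimes Q:\ v\cdot a=qv\}$$
is the stabilizer of $v$ for an action on the finite set of vertices, so it has finite index.

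Reading the oriented hyperplanes crossed by $p$ gives a homomorphism $\Gamma\to L$. The homomorphism $aq\mapsto(e(v,a),q)$ is a left inverse of it. ∎

## 6. Uniform control of roots: proof of the main theorem

Put $G=A\rtimes Q$, with $Q$ a finite group acting on $\Delta$. The members of $\mathcal N$ are normal in $G$. The remaining ingredient is the following statement, proved in §§6.1–6.3.

**Proposition 18.** *For every $N\in\mathcal N$ there is $N'\in\mathcal N$, contained in $N$, with this property: if $g,h\in G$ satisfy $gN'=hN'$ and $g^k=h^k$ for some $k\geqslant1$, then they are conjugate by an element of $N$.*

*Proof of Theorem 12.* Let $L$ have finite index in $G$. Choose $N\in\mathcal N$ inside $L$, and $N'$ as in Proposition 18. By Proposition 15, $N'$ has a separating representation. Condition $(*)$ holds for $N'\subseteq L$, so $L$ has one too, by Proposition 16.

Two elements of a retract of $L$ that are conjugate in $L$ are conjugate in the retract. Restriction therefore proves (b). Case (a) follows from Proposition 17.

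Type (b) passes to finite-index subgroups, by taking preimages under the retraction. So a group of type (c) has a finite-index normal subgroup of type (b). Unique roots make this subgroup torsion-free and give $(*)$. Proposition 16 applies once more. ∎

*Proof of Complement 13.* The hypotheses pass to finite-index subgroups, so it suffices to treat $\Gamma$. We use the reduction argument of [BM15, LLM17].

The entries of a separating representation generate a finitely generated ring $R$. Its fraction field has some finite degree $e$ over a purely transcendental field $\mathbb Q(t_1,\dots,t_d)$. The regular representation embeds $R$ in the $e\times e$ matrices over $\mathbb Z[t_1,\dots,t_d][1/f]$. Here we choose the polynomial $f$ to clear the denominators of the entries of a symmetric generating set of $\Gamma$.

Let $g,h$ be non-conjugate, of length at most $\ell$. The matrix corresponding to $f^{\ell}(\mathrm{Tr}\,\rho(g)-\mathrm{Tr}\,\rho(h))$ has a non-zero polynomial entry. Multiply that entry by $f$ to get a polynomial $F$. Its degree is $O(\ell)$ and its coefficients are at most $\exp O(\ell)$ in absolute value.

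By Chebyshev's estimate for products of primes, there is a prime $p$ with $\deg F<p=O(\ell)$ and $F\not\equiv0\pmod p$. Then $F$ is non-zero at some point of $\mathbb F_p^d$. Evaluation at this point maps $R$ onto a commutative ring $R'$ of order at most $p^{e^2}$, in which the two traces differ. So $g$ and $h$ are non-conjugate in $\mathrm{SL}_n(R')$, a group of order $O(\ell^{e^2n^2})$.

For the Logspace Property, proceed as in [LZ77]. Run through all primes $p=O(\ell)$ and all points of $\mathbb F_p^d$ with $f\neq0$, and compare the two traces. This requires storing only a bounded number of counters and residues, each of $O(\log\ell)$ bits. ∎

### 6.1. Fixed subgroups

Let $P\leqslant Q$, and let $S\subseteq V$ be $P$-invariant. For a $P$-orbit $O$ that is a clique of $\Delta$, put $z_O=\prod_{s\in O}s$. The fixed subgroup $A_S^P$ is the right-angled Artin group on the $z_O$ with $O\subseteq S$, where $z_O$ and $z_{O'}$ commute when $O'\subseteq\mathrm{lk}(O)$; see [Cri00].

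We recall the reason. Reduced words for the same element differ by Moves (I) [Ser89]. If a fixed element can begin with $s^{\epsilon}$, it can begin with every symbol in the orbit of $s^\epsilon$. So that orbit is a clique, and a factor $z_O^\epsilon$ splits off. Moreover, a reduced word in the $z_O$ stays reduced in $A$, since an orbit contained in $\mathrm{lk}(s)$ for one $s\in O$ is contained in $\mathrm{lk}(O)$.

**Lemma 19.** *For every prime $p$ and every $j>0$,*
$$\varinjlim_{N\in\mathcal N}H^j(N\cap A_S^P;\mathbb F_p)=0.$$

*Proof.* We induct on $|S|$, the empty case being trivial. Choose an orbit $O\subseteq S$. If $O$ is not a clique, then $A_S^P=A_{S\setminus O}^P$ and we are done.

Otherwise, $B=A_S^P$ is an HNN extension with stable letter $z_O$, vertex group $B_0=A_{S\setminus O}^P$ and edge group $B_1=A_{S\cap\mathrm{lk}(O)}^P$. The quotient of its Bass–Serre tree by $N\cap B$ is a finite graph $\mathcal G_N$, with vertices $\bar B/\bar B_0$ and edges $\bar B/\bar B_1$.

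The stabilizers are conjugates of $N\cap B_0$ and $N\cap B_1$, whose cohomology is finite-dimensional. By induction, their positive-degree cohomology dies on passing to some $N'\subseteq N$. Since $N$ and $N'$ are normal, this happens for all conjugates at once. By the Mayer–Vietoris sequence of the graph of groups, it remains to prove that
$$\varinjlim H^1(\mathcal G_N;\mathbb F_p)=0.$$

Fix $s\in O$. Let $\mathcal H_N$ be the corresponding graph for the HNN splitting of $A$ with stable letter $s$. It has vertices $\bar A/\bar A_{V\setminus\{s\}}$ and edges $\bar A/\bar A_{\mathrm{lk}(s)}$. Since $z_O\in sA_{V\setminus\{s\}}$, the inclusion $\bar B\subseteq\bar A$ induces a map of graphs $\mathcal G_N\to\mathcal H_N$.

This map is injective. An element of $\bar B\cap\bar A_{V\setminus\{s\}}$ is $P$-fixed, so it lies in $\bar A_{V\setminus\{s'\}}$ for every $s'\in O$. By (3), it lies in $\bar A_{V\setminus O}$. Applying $r_{V\setminus O}$, which maps $B$ to $B_0$, shows that it lies in $\bar B_0$. The same argument with links gives $\bar B\cap\bar A_{\mathrm{lk}(s)}=\bar B_1$.

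Hence $H^1(\mathcal H_N;\mathbb F_p)$ surjects onto $H^1(\mathcal G_N;\mathbb F_p)$. It also injects into $H^1(N;\mathbb F_p)$, naturally in $N$. Every homomorphism $N\to\mathbb F_p$ vanishes on a smaller member of $\mathcal N$, so the direct limits of all three groups vanish. ∎

### 6.2. Fixed points in finite quotients

**Lemma 20.** *For every $N\in\mathcal N$ there is $N'\in\mathcal N$, contained in $N$, such that for all $q\in Q$ and $x\in A$,*
$$q(x)\equiv x\pmod{N'}\quad\Longrightarrow\quad x\in NA^{\langle q\rangle}.$$

*Proof.* Let $X$ be the universal cover of the Salvetti complex of $A$. It is a CAT(0) cube complex with vertex set $A$, on which $G$ acts and $A$ acts freely. For $P\leqslant Q$, let $F_N^P$ be the fixed set of $P$ in $X/N$.

By path lifting, the component of $F_N^P$ containing the base vertex is $X^P/(N\cap A^P)$. Since $X^P$ is convex, this *base component* is a classifying space for $N\cap A^P$. Consider the statement

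> $\mathsf C(P)$: for each $N$ there is $N'\subseteq N$ such that $F_{N'}^P$ maps into the base component of $F_N^P$.

It holds for the trivial group. Suppose it holds for $P$, and let $P$ be normal of prime index $p$ in $P'\leqslant Q$. By $\mathsf C(P)$ and Lemma 19, the direct limit of $H^*(F_N^P;\mathbb F_p)$ is the cohomology of a point.

Apply the localization theorem [Bro82, Chapter VII] to the action of $P'/P\cong\mathbb Z/p$ on the finite complex $F_N^P$. For $j>\dim X$, it gives natural isomorphisms
$$H^j_{\mathbb Z/p}(F_N^P;\mathbb F_p)\cong H^j_{\mathbb Z/p}(F_N^{P'};\mathbb F_p)\cong\bigoplus_iH^i(F_N^{P'};\mathbb F_p).$$
By the spectral sequence for equivariant cohomology, the left side has direct limit $H^j(\mathbb Z/p;\mathbb F_p)=\mathbb F_p$. So $\varinjlim H^0(F_N^{P'};\mathbb F_p)$ consists of constants. The indicator function of the base component therefore becomes constant in a further cover. This is $\mathsf C(P')$.

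It follows that $\mathsf C(\langle q\rangle)$ holds for every $q$. Choose one $N'$ for all $q\in Q$, and apply the statement to the fixed vertex $N'x$. ∎

### 6.3. Proof of Proposition 18

Take $N'$ from Lemma 20. Replacing $k$ by a multiple and conjugating both elements, assume that $w=g^k=h^k$ lies in $A$ and is cyclically reduced. Let $S\subseteq V$ be its set of underlying letters, with connected components $S_i$.

Servatius's centralizer theorem [Ser89] states that
$$C_A(w)=\prod_i\langle w_i\rangle\times A_{\mathrm{lk}(S)},$$
where $w_i\in A_{S_i}$ and $w$ is a product of positive powers of the $w_i$.

Write $g=aq$ and $h=a'q$. The cyclically reduced words $q(w)$ and $w$ are conjugate, hence cyclically equivalent. So $q(S)=S$, and the two words are conjugate within $A_S$. Together with the description of $C_A(w)$, this gives $a,a'\in A_S\times A_{\mathrm{lk}(S)}$.

Write $a=a_1a_2$ and $a'=a_1'a_2'$ accordingly, and put $g_j=a_jq$, $h_j=a_j'q$. The two retractions commute with $q$ and preserve $N'$. Hence
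$$g_1^k=h_1^k=w,\qquad g_2^k=h_2^k=1,\qquad h_jg_j^{-1}\in N'.$$

*The first factor.* The element $x=h_1g_1^{-1}$ lies in $\Lambda=N'\cap\prod_i\langle w_i\rangle$. Since $N'$ is preserved by each $r_{S_i}$, this lattice has a basis of positive powers $w_i^{e_i}$. Conjugation by $g_1$ permutes the groups $A_{S_i}$, fixes $w$ and preserves $N'$. It therefore permutes this basis.

In additive notation, the equation $(xg_1)^k=g_1^k$ reads $\sum_{j=0}^{k-1}g_1^j\cdot x=0$. So the coordinates of $x$ sum to zero along each cycle of the permutation. Thus $x=u-g_1\cdot u$ for some $u\in\Lambda$. In other words,
$$h_1=ug_1u^{-1},\qquad u\in N\cap A_S.$$

*The second factor.* An element of finite order in $G$ fixes a point of $X$, and hence preserves a cube. Since $G$ preserves edge orientations, the element fixes the initial vertex of that cube. So $g_2=\alpha q\alpha^{-1}$ and $h_2=\beta q\beta^{-1}$ for some $\alpha,\beta\in A$.

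The element $\alpha^{-1}\beta$ is fixed by $q$ modulo $N'$. By Lemma 20 it lies in $NA^{\langle q\rangle}$, so $g_2$ and $h_2$ are conjugate by an element of $N$. Applying $r_{\mathrm{lk}(S)}$ gives
$$h_2=vg_2v^{-1},\qquad v\in N\cap A_{\mathrm{lk}(S)}.$$

Combining the two factors, $h=(uv)g(uv)^{-1}$ with $uv\in N$. ∎

## Appendix A. Proof of Proposition 8

Let $C,C'$ be the two sets, and put $E=C\cup C'$. Write the group as $\mathbb Z^r\times\mathbb Z/d$. Using a suitable map $\mathbb Z^r\to\mathbb Z/p$, with $p$ a large prime, we obtain a homomorphism to a finite cyclic group that is injective on $E+E-E$.

The images of $C$ and $C'$ have the same correlation, namely the push-forward of the original one. If the images are translates, the translation is the image of some $c'-c$. Injectivity then gives $C'=C+c'-c$. So we may work in $\mathbb Z/m$.

For a character $\chi$, put $f(\chi)=\sum_{c\in C}\chi(c)$, and define $f'$ likewise. The Fourier transform of the hypothesis is
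$$\prod_{j=0}^5f(\chi_j)=\prod_{j=0}^5f'(\chi_j)\qquad\text{whenever }\prod_{j=0}^5\chi_j=1.$$
In particular $f(1)=f'(1)>0$. So the same identity holds with fewer than six factors, and $|f|=|f'|$.

Let $\Sigma$ be the common support, and put $\varphi=f'/f$ on $\Sigma$. Then $\varphi$ respects every multiplicative relation involving at most six elements of $\Sigma$. By Galois conjugation, $\Sigma$ contains with each $\chi$ all generators of $K=\langle\chi\rangle$.

Fix such a $K$. The products of two generators of $K$ are exactly the elements of the subgroup $K^2$ of squares. By the Chinese remainder theorem, it suffices to check this for groups of prime-power order, where it is immediate. Define
$$\varphi_K(\chi_1\chi_2)=\varphi(\chi_1)\varphi(\chi_2)$$
for generators $\chi_1,\chi_2$. Relations of length four show that this is well defined on $K^2$. Relations of length six show that it is a homomorphism.

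If $|K|$ is odd, then $K^2=K$, and relations of length three show that $\varphi_K=\varphi$ on generators. If $|K|$ is even, extend $\varphi_K$ to $K$ by $\varphi_K(\chi)=\varphi(\chi)$. This is consistent because $\varphi_K(\chi^2)=\varphi(\chi)^2$. Evaluating at $\chi\chi_1$ shows again that $\varphi_K(\chi_1)=\varphi(\chi_1)$ for every generator $\chi_1$.

Every element of $K$ is a product of at most three generators. Relations of length at most six therefore give $\varphi_K=\varphi_{K'}$ on $K\cap K'$.

Each $\varphi_K$ is evaluation at an integer $x_K$, determined modulo $|K|$. We have just shown that $x_K\equiv x_{K'}$ modulo $\gcd(|K|,|K'|)$. The Chinese remainder theorem gives one integer $x$ congruent to all the $x_K$. Then $f'(\chi)=\chi(x)f(\chi)$ for every character $\chi$, and so $C'=C+x$. ∎

## References

[Ago13] I. Agol, *The virtual Haken conjecture*, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

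[BM15] K. Bou-Rabee and D. B. McReynolds, *Extremal behavior of divisibility functions*, Geom. Dedicata 175 (2015).

[Bro82] K. S. Brown, *Cohomology of Groups*, Springer, 1982.

[BW12] N. Bergeron and D. T. Wise, *A boundary criterion for cubulation*, Amer. J. Math. 134 (2012).

[BZ24] M. Boggi and P. Zalesskii, *Finite subgroups of the profinite completion of good groups*, preprint, 2024.

[Cri00] J. Crisp, *Symmetrical subgroups of Artin groups*, Adv. Math. 152 (2000).

[DFP22] J. Deré, M. Ferov and M. Pengitore, *Survey on effective separability*, arXiv:2201.13327.

[Dou21] D. C. Douglas, *Quantum traces for $\mathrm{SL}_n(\mathbb C)$: the case $n=3$*, arXiv:2101.06817.

[FG06] V. Fock and A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[GM95] F. A. Grünbaum and C. C. Moore, *The use of higher-order invariants in the determination of generalized Patterson cyclotomic sets*, Acta Cryst. A51 (1995).

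[Hor72] R. D. Horowitz, *Characters of free groups represented in the two-dimensional special linear group*, Comm. Pure Appl. Math. 25 (1972).

[HW08] F. Haglund and D. T. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[HWZ13] E. Hamilton, H. Wilton and P. Zalesskii, *Separability of double cosets and conjugacy classes in 3-manifold groups*, J. Lond. Math. Soc. 87 (2013).

[Kap26] I. Kapovich, *On quantitative aspects of trace polynomials*, arXiv:2605.25265.

[KM11] M. Kassabov and F. Matucci, *Bounding the residual finiteness of free groups*, Proc. Amer. Math. Soc. 139 (2011).

[LLM17] S. Lawton, L. Louder and D. B. McReynolds, *Decision problems, complexity, traces, and representations*, Groups Geom. Dyn. 11 (2017), 165–188.

[LMW02] J. Loeffler, J. Meier and J. Worthington, *Graph products and Cannon pairs*, Internat. J. Algebra Comput. 12 (2002).

[LZ77] R. J. Lipton and Y. Zalcstein, *Word problems solvable in logspace*, J. ACM 24 (1977).

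[Mil71] C. F. Miller III, *On Group-Theoretic Decision Problems and Their Classification*, Princeton University Press, 1971.

[Min12] A. Minasyan, *Hereditary conjugacy separability of right angled Artin groups and its applications*, Groups Geom. Dyn. 6 (2012).

[MZ16] A. Minasyan and P. Zalesskii, *Virtually compact special hyperbolic groups are conjugacy separable*, Comment. Math. Helv. 91 (2016).

[Peb04] L. Pebody, *The reconstructibility of finite abelian groups*, Combin. Probab. Comput. 13 (2004).

[Ser89] H. Servatius, *Automorphisms of graph groups*, J. Algebra 126 (1989).

[Vie86] G. X. Viennot, *Heaps of pieces, I: basic definitions and combinatorial lemmas*, Lecture Notes in Math. 1234, Springer, 1986.

[Wis21] D. T. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Princeton University Press, 2021.
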